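# Frozen percolation and critical forest fires exist on nonamenable Cayley graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In frozen percolation, clusters stop growing when they become infinite. In the infinite-parameter forest fire, they burn when they become infinite, and then regrow. Neither process exists on $\mathbb Z^2$. We prove that both exist on every nonamenable unimodular transitive graph, and that the forest fire has a stationary version whose state is critical. We also construct frozen percolation on $\mathbb Z^d$, for every $d\ge1$, with long-range rates $\|x-y\|^{-d-\alpha}$, $0<\alpha<d$. The starting point is van den Berg and Nolin's idea of treating burnt clusters as impurities in independent percolation.

## 1. Introduction

### 1.1 The problem and previous results

The rules "freeze a cluster when it becomes infinite" and "burn a cluster when it becomes infinite" need not define a process. On which graphs they do has been a basic question since Aldous [2] and van den Berg and Brouwer [5]. The best previous results are the following.

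- **Trees.** Aldous [2] constructed frozen percolation on the 3-regular tree by solving a distributional recursion; see also [20]. The method depends on the absence of cycles. For the forest fire, Graf [10, §1.1] records that existence is unknown even on regular rooted trees. Van den Berg and Tóth [7] constructed a spatially inhomogeneous version on a half-line.
- **Complete graphs.** Self-organized criticality of the mean-field models was proved by Ráth [19] and Ráth and Tóth [22].
- **Non-existence.** On $\mathbb Z^2$, frozen percolation does not exist (Benjamini and Schramm; see [2, 7]). Nor does the forest fire (Kiss, Manolescu and Sidoravicius [15]).
- **One fire.** Removing the barely supercritical infinite clusters *once* does not prevent quick recovery. This was proved on nonamenable unimodular transitive graphs by Ahlberg, Sidoravicius and Tykesson [4], and on high-dimensional lattices by Ahlberg, Duminil-Copin, Kozma and Sidoravicius [3]. The October 2026 account in [21, §2.1.1] describes these results as the first step of a construction.

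We carry out the construction on all the graphs considered in [4]. To our knowledge, frozen percolation had not been constructed on any transitive graph with $p_c<1$ other than trees, and the forest fire had not been constructed on any transitive graph with $p_c<1$.

### 1.2 Results

We work in two settings, each with a vertex set $V$, a root $o$, edge rates $J_e$ and a symmetry group $\Gamma$.

**(N)** $G=(V,E)$ is a connected, transitive, unimodular, nonamenable graph of finite degree $\Delta$. Here $J_e=1$ and $\Gamma=\mathrm{Aut}(G)$. This includes every Cayley graph of a finitely generated nonamenable group.

**(L)** $V=\mathbb Z^d$ with $d\ge1$, all pairs are edges, and $\Gamma$ is the group of translations. The rates $J_{xy}=J(x-y)=J(y-x)$ satisfy $\sum_xJ(x)<\infty$ and $J(x)\ge c_0\|x\|_\infty^{-d-\alpha}$ for $x\neq 0$, where $c_0>0$ and $0<\alpha<d$.

Let $(T_e)$ be independent exponential clocks with rates $J_e$. Let $t_c$ be the threshold for $\{e:T_e\le t\}$ to contain an infinite cluster. A *frozen percolation* is a random edge set $O$, coupled with the clocks, such that almost surely, for every edge $e$,
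$$e\in O\iff\text{neither endpoint of $e$ is in an infinite cluster of }\{f\in O:T_f<T_e\}.\tag{1}$$
In setting (N), the substitution $U_e=1-e^{-T_e}$ gives the usual formulation [20, Theorem 1]. The edges open at time $t$ are those of $O$ with $T_e\le t$. Let $\tau(v)\in[0,\infty]$ be the time at which the cluster of $v$ becomes infinite.

**Theorem A.** *In settings (N) and (L) there is a $\Gamma$-invariant frozen percolation with the following properties.*

*(a) The law of $\tau(o)$ has no atom in $[0,\infty)$, and $\mathbb P(\tau(o)\le t)>0$ if and only if $t>t_c$.*

*(b) For each $t$, given the set $\{v:\tau(v)>t\}$, the clocks of the edges inside it are independent with their original laws.*

*(c) For $M\ge2$, the probability that $\tau(o)>t$ and the cluster of $o$ at time $t$ has at least $M$ vertices is at most*
$$C(\log M)^{-c}\ \text{ in (N)},\qquad CM^{-(d-\alpha)/(4(d+\alpha))}\ \text{ in (L)}.$$
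*The constants $c,C>0$ are uniform over bounded sets of times.*

In setting (N), an *infinite-parameter forest fire* is a process $\eta_t\in\{0,1\}^V$ with càdlàg coordinates, together with independent rate-one Poisson processes of *seeds* at the sites. Future seeds must be independent of the past of both processes. Almost surely, for all $v$ and $t$:

- **(F1)** if $\eta_{t-}(v)=0$, then $\eta_t(v)=1$ exactly when a seed falls on $v$ at time $t$;
- **(F2)** if $\eta_{t-}(v)=1$, then $\eta_t(v)=0$ ("$v$ burns") exactly when the occupied cluster of $v$ in $\eta_{t-}$ is infinite.

**Theorem B.** *Assume (N).*

*(a) There is a $\Gamma$-invariant infinite-parameter forest fire started from the empty configuration. The root burns by time $t$ with positive probability if and only if $1-e^{-t}>p_c^{\rm site}(G)$.*

*(b) There is a $\Gamma$-invariant infinite-parameter forest fire that is stationary in time. The cluster $K(o)$ of the root in $\eta_0$ satisfies*
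$$\frac cM\le\mathbb P(|K(o)|\ge M)\le Ce^{-c\sqrt{\log M}}\qquad(M\ge1).$$
*For every $\varepsilon>0$, adding an independent Bernoulli set of density $\varepsilon$ to $\eta_0$ creates an infinite cluster with positive probability.*

The stationary state is therefore critical: its clusters are finite, their mean size is infinite, and any sprinkling can make them percolate.

The proofs apply to *every* subsequential limit of the natural discrete-time models with vanishing lightning. For Theorem B this is the Drossel–Schwabl model [9] with instantaneous burning. We do not prove that the limits are unique. We also do not settle the nearest-neighbour problem on $\mathbb Z^d$, $d\ge3$ [20, Question 10].

### 1.3 Method

Van den Berg and Nolin [6, §6.2] observed that a fire reveals only the burnt cluster and its boundary, so that the rest of the forest can be resampled. They used this to compare a planar forest near the critical time with independent percolation perforated by heavy-tailed impurities. We keep the exact identity behind that comparison: at *every* time, the forest is independent percolation in the environment left by past fires. Mean-field versions of this identity appear in [8, 21].

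This lets us apply an estimate of Aizenman, Kesten and Newman [1], in the form developed by Hutchcroft [11–13]: two distinct large finite clusters are rarely adjacent. As in [11, 12], we combine it with a bound on connection probabilities, here Schramm's lemma (see [17]).

That strategy requires joining two nearby clusters at a controlled cost. The main difficulty is that the impurities may block every short path. Section 4 shows that they can be repaired along a path without changing the rest of the history. Section 6 deals with the corresponding obstruction for forest fires, which is recently burnt sites.

## 2. Tools

We use three standard facts.

**Mass transport.** If $F(x,y)$ is a random function with $\Gamma$-invariant law, then $\mathbb E\sum_yF(o,y)=\mathbb E\sum_yF(y,o)$, provided $F\ge0$ or $\mathbb E\sum_y|F(o,y)|<\infty$.

**Finite energy.** Let $\omega$ have independent coordinates, and obtain $\omega'$ by prescribing finitely many of them. Then $\mathbb P(\omega'\in\mathcal E)\le q^{-1}\mathbb P(\omega\in\mathcal E)$, where $q$ is the probability of the prescribed values.

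**Markov property.** In independent bond percolation, let $B$ be the union of the clusters meeting a fixed vertex set $A$. Given $B$, the edges with no endpoint in $B$ are independent with their original laws. Indeed, for a finite edge set $S$, one can decide with $S$ deleted whether $S$ avoids $B$, and compute $B$ if it does. The same holds in site percolation for the sites outside $A\cup B\cup\partial B$, where $\partial B$ is the outer vertex boundary.

In setting (N), let $(X_i)$ be simple random walk from $o$, independent of everything else. Let $P$ be its transition operator and $\rho=\|P\|_{\ell^2\to\ell^2}$. Nonamenability gives $\rho<1$ (Kesten's criterion [14]).

**Lemma 1.** *In setting (N), consider an invariant percolation whose clusters are all finite, and let $\theta=\mathbb P(|K(o)|\ge M)$. For every $r\ge1$,*
$$\theta^2\le\rho^{2r}+\mathbb P(X_0,X_{2r}\text{ lie in distinct clusters of size at least }M).$$

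*Proof.* Let $f(v)=\mathbf 1\{|K(v)|\ge M\}$. By mass transport and Jensen's inequality,
$$\mathbb E[f(X_0)f(X_{2r})]=\mathbb E[(P^rf)(o)^2]\ge\theta^2.$$
Mass transport also lets us average the starting point over its cluster $K=K(o)$. This gives Schramm's bound
$$\mathbb P(X_{2r}\in K)=\mathbb E\big[|K|^{-1}\langle\mathbf 1_K,P^{2r}\mathbf 1_K\rangle;\,K\neq\emptyset\big]\le\rho^{2r}.$$
Subtracting proves the lemma. ∎

The next lemma is a version of Hutchcroft's two-ghost inequality in a random environment [12, 13]. We include a proof.

**Lemma 2.** *Let $M\ge1$.*

*(i) In setting (N) or (L), let $(W,\omega)$ be invariant. Suppose that, given $W\subset V$, $\omega$ is independent bond percolation on $W$ with $p_e=1-e^{-tJ_e}$, where $t>0$, and that all its clusters are finite. Let $\mathcal S_{xy}$ be the event that $x,y\in W$ lie in distinct clusters of size at least $M$. For symmetric invariant edge weights $w\ge0$ with $w_{o\cdot}$ finitely supported,*
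$$\sum_yw_{oy}\mathbb P(\mathcal S_{oy})\le\frac{20\sigma}{\sqrt M},\qquad\text{where }\ \sigma^2=\sum_y\frac{w_{oy}^2}{tJ_{oy}}.$$

*(ii) In setting (N), let $(p,\eta)$ be invariant. Suppose that, given $p\in[0,1]^V$, $\eta$ is independent site percolation with probabilities $p(v)$, and that all its clusters are finite. Let $\mathcal S_v$ be the event that $v$ is vacant and adjacent to two distinct clusters of size at least $M$. Then*
$$\mathbb E[p(o)\mathbf 1_{\mathcal S_o}]\le11\sqrt{\Delta/M}.$$

*Proof.* If a martingale satisfies $\mathbb EY_j^2\le\sigma^2j$ for $j\ge1$, Doob's inequality on dyadic blocks gives
$$\mathbb E\sup_{j\ge1}\frac{|Y_j|}{j\vee M}\le\sum_{i\ge0}\frac{2\sigma\sqrt{2^{i+1}M}}{2^iM}\le\frac{10\sigma}{\sqrt M}.\tag{2}$$
Put $\phi(K)=\min(|K|/M,1)$. This function is subadditive, and $\phi(K)/|K|=1/(|K|\vee M)$.

(i) For an edge $e$ inside $W$, let $\xi_e=1$ if $e$ is closed and $\xi_e=-(1-p_e)/p_e$ if it is open. For other edges let $\xi_e=0$. Given $W$, these variables are independent and centred, with variance at most $1/(tJ_e)$. Define
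$$\Phi_e=\xi_e\sum_{K\text{ touching }e}\phi(K).$$
Take $e$ inside $W$, and condition on $W$ and all other edges. If the endpoints of $e$ are connected without $e$, the conditional mean of $\Phi_e$ is zero. Otherwise it is
$$(1-p_e)\big[\phi(K_1)+\phi(K_2)-\phi(K_1\cup K_2)\big],$$
where $K_1,K_2$ are their clusters with $e$ closed. The bracket is nonnegative, and it equals $1$ when both clusters have size at least $M$. Hence $\mathbb E\Phi_e\ge\mathbb P(\mathcal S_e)$.

Let each edge $e$ send mass $w_e\xi_e\phi(K)/|K|$ to every vertex of every cluster $K$ touching it, half from each endpoint. Mass transport gives
$$\frac12\sum_yw_{oy}\mathbb E\Phi_{oy}=\mathbb E\Big[\frac1{|K(o)|\vee M}\sum_{e\text{ touching }K(o)}w_e\xi_e\Big].$$
Explore $K(o)$ one vertex at a time, revealing all unrevealed edges at the current vertex. Let $Y_j$ be the sum of the revealed $w_e\xi_e$ after $j$ vertices, held constant once the cluster is exhausted. This is a martingale with $\mathbb EY_j^2\le\sigma^2j$. The sum on the right above is $Y_{|K(o)|}$, so (2) applies.

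(ii) Let $\xi_v=p(v)-\eta(v)$ and $\Phi_v=\xi_v\sum_{K:\,v\in K\cup\partial K}\phi(K)$. Let $K_i$ be the clusters adjacent to $v$ when $v$ is made vacant. Given $p$ and the other sites, the mean of $\Phi_v$ is
$$p(v)(1-p(v))\Big[\sum_i\phi(K_i)-\phi\Big(\{v\}\cup\bigcup_iK_i\Big)\Big].$$
The bracket is at least $-1/M$, and at least $1$ if two of the $K_i$ have size at least $M$. So $\mathbb E\Phi_o\ge\mathbb E[p(o)\mathbf 1_{\mathcal S_o}]-1/M$.

Transport mass as in (i). To explore, reveal $o$, and then the neighbours of one cluster vertex at a time. The resulting martingale has $\mathbb EY_j^2\le(1+\Delta j)/4\le\Delta j$. By (2), $\mathbb E\Phi_o\le10\sqrt{\Delta/M}$. ∎

## 3. Frozen percolation with lightning

Fix $h,\zeta\in(0,1]$. Independently of the clocks, lightning strikes each vertex at rate $\zeta$. Let $A_k$ be the set struck during $((k-1)h,kh]$. Put $W_0=V$. At step $k\ge1$:

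- $\mathcal G_k$ is the graph on $W_{k-1}$ formed by the edges with $T_e\le kh$;
- $B_k$ is the union of the components of $\mathcal G_k$ that meet $A_k$;
- $W_k=W_{k-1}\setminus B_k$.

In this model we set $\tau(v)=kh$ for $v\in B_k$, and $\tau(v)=\infty$ if $v$ is never removed. The components of $\mathcal G_k$ inside $W_k$ are the *live clusters* at step $k$. They are almost surely finite, because $A_k$ is independent of $\mathcal G_k$ and has positive density. Let $\theta_k(M)$ be the probability that $o$ lies in a live cluster of size at least $M$ at step $k$.

Let $\mathcal H_k$ be generated by all the lightning and by $B_1,\dots,B_k$.

**Lemma 3 (impurities).** *Given $\mathcal H_k$, the clocks of the edges inside $W_k$ are independent with their original laws. For each edge $e=xy$, the variable $\mu_e=\min(\tau(x),\tau(y))$ is independent of $T_e$.*

*Proof.* Let $S$ be a finite edge set, and compare the process with the one in which $S$ is deleted. Suppose they agree before step $j$ and no endpoint of $S$ has yet been removed. A shortest path in $\mathcal G_j$ from $A_j$ to the endpoints of $S$ uses no edge of $S$. So at step $j$ an endpoint is removed in both processes or in neither. In the latter case $B_j$ is the same in both.

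Thus the first step at which an endpoint of $S$ is removed, and the history before that step, do not depend on $(T_e)_{e\in S}$. Both claims follow. ∎

We need bounds on $\theta_k(M)$ that survive as $h,\zeta\to0$. Write $|J|=\sum_yJ_{oy}$. If $kh\le1/(2|J|)$, summing over paths bounds the mean cluster size by $2$, so $\theta_k(M)\le2/M$. In Propositions 4 and 8 we may therefore assume that the time is at least $1/(2|J|)$.

**Proposition 4.** *In setting (L), let $\gamma=(d-\alpha)/(2(d+\alpha))$. Then $\theta_k(M)\le CM^{-\gamma/2}$ for all $M\ge2$, with $C$ independent of $k,h,\zeta$.*

*Proof.* Let $a$ be the probability that $o$ lies in a live cluster with size in $[M,M^{1+\gamma})$. Let $R=\lceil M^{(1+2\gamma)/d}\rceil$, and let $U,U'$ be independent uniform points of $\{1,\dots,R\}^d$. By Cauchy–Schwarz, both points lie in such clusters with probability at least $a^2$. They lie in the same such cluster with probability at most $M^{1+\gamma}R^{-d}\le M^{-\gamma}$.

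For distinct clusters, use Lemmas 3 and 2(i) with $w_{xy}=\mathbb P(U-U'=x-y)$ for $x\ne y$. We have $\sum_yw_{oy}^2\le R^{-d}$, and $J\ge c_0R^{-d-\alpha}$ on the support of $w$. Hence $\sigma^2\le CR^\alpha$. Since $(1+2\gamma)\alpha/d=1-2\gamma$,
$$a^2\le M^{-\gamma}+C\sqrt{R^\alpha/M}\le C'M^{-\gamma}.$$
Apply this with $M^{(1+\gamma)^j}$ in place of $M$, take square roots, and sum over $j\ge0$. This covers all sizes at least $M$, because live clusters are finite. ∎

## 4. Repairing the impurities

Assume (N). Fix a step $\kappa$ with $t=\kappa h\le\bar t$. Constants in this section depend only on $G$ and $\bar t$.

Reviving a removed vertex may disconnect other vertices from the lightning that removed them. We first show that the disconnected pieces are usually small.

For $k\le\kappa$, call a directed edge $f=(x,y)$ of $\mathcal G_k$ a *$k$-stalk* if, in $\mathcal G_k-xy$, the vertex $x$ is connected to $A_k$ and $y$ is not. Call $y$ the *head* of $f$, and let $Q_f$ be its component in $\mathcal G_k-xy$. Then $Q_f\subset B_k$. Since $A_k$ is independent of $\mathcal G_k$, every $Q_f$ is almost surely finite. A *stalk* is a $k$-stalk for some, necessarily unique, $k\le\kappa$.

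**Lemma 5.** *For an integer $L\ge1$, let $\beta$ be the expected number of stalks $f$ with head $o$ and $|Q_f|\ge L$. Then $\beta\le CL^{-1/4}$.*

*Proof.* Call a stalk *large* if $|Q_f|\ge L$, and call $\lfloor|Q_f|/L\rfloor$ its *index*. Sums over $f$ below run over large stalks with head $o$.

*Step 1: grouping the stalks.* Contract $A_k\cap W_{k-1}$ to a root. The $k$-stalks are the bridges of the root's component, directed away from the root. So, over all $k\le\kappa$, the sets $Q_f$ are distinct and any two are nested or disjoint. Each lies in a maximal one, because the stalks above it all lie on one finite path to the root.

Declare two large stalks equivalent if they have the same index and their sets are nested. A set of index $i\ge1$ cannot contain two disjoint sets of index $i$. This is therefore an equivalence relation, and its classes are finite chains. Let $n(f)$ be the size of the class of $f$.

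Order the classes by inclusion of their largest sets. We claim that there are at most $2i-1$ classes at or below a class of index $i$. Its immediate successors have indices $i_1,\dots,i_m<i$ with $\sum_ji_j\le i$. By induction the count is at most $1+\sum_j(2i_j-1)$. This is at most $2i-1$ in each of the cases $m=0$, $m=1$ and $m\ge2$.

So a maximal set $Q$ contains at most $2|Q|/L$ classes. Let the head of each large stalk $f$ spread mass $1/n(f)$ uniformly over the maximal set containing it. Each vertex receives at most $2/L$, so
$$\mathbb E\sum_f\frac1{n(f)}\le\frac2L.\tag{3}$$

*Step 2: pivotal edges.* Consider Bernoulli($p$) bond percolation on any graph with degrees at most $\Delta$, and the event $\mathcal E=\{|K(y)|\ge L\}$. We claim that
$$\mathbb E\,\#\{\text{open pivotal edges for }\mathcal E\}\le\sqrt{\Delta Lp/(1-p)}.\tag{4}$$
This is the argument of O'Donnell and Servedio [18]. Explore the cluster edge by edge until $\mathcal E$ is decided. At most $\Delta L$ edges are queried, and they include every pivotal edge. Let $Y=\sum_{e\text{ queried}}(\omega_e-p)$, so that $\mathbb EY^2\le\Delta Lp(1-p)$. Whether $e$ is queried does not depend on $\omega_e$. Hence $\mathbb E[Y\mathbf 1_{\mathcal E}]=p(1-p)\sum_e\mathbb P(e\text{ is pivotal})$, and Cauchy–Schwarz gives (4).

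*Step 3: classes are short.* Let $n_-(f)$ count the stalks strictly below $f$ in its class. Deleting one of them, say $f'$, leaves the head of $f$ in a component of $Q_f$ with $|Q_f|-|Q_{f'}|<L$ vertices. So each is an open pivotal edge as in Step 2.

Fix $k$ and a neighbour $x$ of $o$. Let $B'$ be the set connected to $A_k$ in $\mathcal G_k-xo$. If $f=(x,o)$ is a $k$-stalk, then $x\in B'$ and $o\in W_{k-1}\setminus B'$. Given $\mathcal H_{k-1}$ and such a $B'$, the configuration on $W_{k-1}\setminus B'$ is Bernoulli($1-e^{-kh}$), by Lemma 3 and the Markov property. The set $Q_f$ is the cluster of $o$ in this configuration. By (4),
$$\mathbb E[n_-(f);\ f\text{ is a large $k$-stalk}]\le\sqrt{\Delta Le^t}\;\mathbb P(x\in B_k).$$
The probabilities on the right sum to at most $1$ over $k$, which makes the bound independent of $h$. Thus $\mathbb E\sum_fn_-(f)\le C\sqrt L$.

By mass transport, the same bound holds for the stalks strictly above $f$ in its class. Since $\beta\le\Delta$, we get $\mathbb E\sum_fn(f)\le C'\sqrt L$. Cauchy–Schwarz and (3) give $\beta^2\le2C'L^{-1/2}$. ∎

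Let $Z$ be a finite connected set containing $o$. A *piece* at step $k$ is a component of $\mathcal G_k-Z$ that lies in $B_k$ and does not meet $A_k$. Let $D_k$ be the union of $B_k\cap Z$ and all pieces at step $k$. Put $D=\bigcup_{k\le\kappa}D_k$.

The pieces, over all steps, are disjoint, and each contains a neighbour of $Z$. So there are at most $\Delta|Z|$ of them, and $D\cup Z$ is connected.

**Lemma 6.** $\mathbb P\big(|D|>(\Delta L+1)|Z|\big)\le e^{C|Z|}L^{-1/4}$.

*Proof.* On this event some piece $Q$, at some step $k$, has at least $L$ vertices. Delete the edges of $\mathcal G_k$ touching $Z$ one at a time. The set $Q$ stays connected, and one of the deletions separates it from $A_k$. So there are a set $S$ of edges touching $Z$ and a directed edge $f$ touching $Z$ such that $f$ is a large $k$-stalk of $\mathcal G_k-S$.

Given $\mathcal H_{k-1}$, the graph $\mathcal G_k$ is Bernoulli percolation on $W_{k-1}$. By finite energy, this event for fixed $(k,S,f)$ has probability at most $e^{t\Delta|Z|}\,\mathbb P(f\text{ is a large $k$-stalk})$. Summing over $k$, $S$ and $f$ gives at most $(2e^t)^{\Delta|Z|}\cdot2\Delta|Z|\,\beta$. Now apply Lemma 5. ∎

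**Lemma 7 (repair).** *Suppose no vertex of $D$ is struck by time $t$. Change the clocks of all edges touching $D$ to values larger than $t$, and mark the new process by primes. Then $W'_k=W_k\cup D$ for all $k\le\kappa$. In particular $Z\subset W'_\kappa$, and every old live cluster at step $\kappa$ is still a live cluster.*

*Proof.* We use induction on $k$, the case $k=0$ being trivial. Suppose $W'_{k-1}=W_{k-1}\cup D$. The vertices of $D$ are isolated in $\mathcal G'_k$ and are not struck. So $B'_k$ is the set connected to $A_k$ in $\mathcal G_k-D$, and $B'_k\subset B_k\setminus D_k$.

Conversely, let $v\in B_k\setminus D_k$. Its component in $\mathcal G_k-Z$ meets $A_k$ and is disjoint from $D_k$. This component lies in $B_k$, so it is also disjoint from $D_j\subset B_j$ for $j\ne k$. Hence $v\in B'_k$. Thus $B'_k=B_k\setminus D_k$, which completes the induction.

The last statement holds because $Z\setminus W_\kappa\subset D$ and no edge inside $W_\kappa$ has been changed. ∎

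**Proposition 8.** *For $M\ge2$, $\ \theta_\kappa(M)^2\le C(\log M)^{-c}+M^{1/4}\zeta$.*

*Proof.* We may assume that $t\ge1/(2\Delta)$ and that $M$ is large. Fix a walk $o=x_0,\dots,x_{2r}$ with range $Z$. Let $\mathcal E$ be the event that $x_0$ and $x_{2r}$ lie in distinct live clusters of size at least $M$ at step $\kappa$. Let $\mathcal E'=\mathcal E\cap\{Z\subset W_\kappa\}$.

On $\mathcal E'$, open the edges of the walk in order. Just before its two ends become connected, $\mathcal S_{x_{i-1}x_i}$ holds for the next edge $x_{i-1}x_i$. Use Lemma 3, finite energy given $W_\kappa$, and Lemma 2(i) with $w=1$ on $E$. This gives
$$\mathbb P(\mathcal E')\le2r(1-e^{-t})^{-2r}\,CM^{-1/2}.\tag{5}$$

Put $m=(\Delta L+2)|Z|$. Suppose that $\mathcal E$ holds, that $|D\cup Z|\le m$, and that the ball of radius $m$ about $o$ is not struck by time $t$. By Lemma 7, adding $t$ to every clock touching $D$ produces a configuration in $\mathcal E'$.

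There are at most $\Delta^{2m}$ connected sets of size at most $m$ containing $o$. Hence there are at most $(2\Delta^2)^m$ possible values of $D$. For each fixed value, the shifted clocks have the law of the original clocks conditioned on an event of probability at least $e^{-t\Delta m}$, by memorylessness. So the situation of the previous paragraph has probability at most $(2\Delta^2e^{t\Delta})^m\,\mathbb P(\mathcal E')$.

Combine this with (5), Lemma 6 and a union bound for the lightning. Averaging over the walk and using Lemma 1, we obtain
$$\theta_\kappa(M)^2\le\rho^{2r}+e^{C_1r}L^{-1/4}+e^{C_1rL}\big(M^{-1/2}+\zeta\big).$$
Take $L=\lceil e^{4(C_1+1)r}\rceil$ and $r=\lfloor c_1\log\log M\rfloor$, with $c_1>0$ small enough that $C_1rL\le\frac14\log M$. ∎

## 5. Proof of Theorem A

Let $h_n,\zeta_n\to0$, and write $(T^n,\tau^n)$ for the model of Section 3. Give the coordinates $\tau^n(v)$ the compact topology of $[0,\infty]$. For each vertex $v$ and integer $m$, also record the finite set $\{e\ni v:T^n_e\le m\}$ as a discrete coordinate. This matters only in setting (L).

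The laws are tight. Take any convergent subsequence. By Skorokhod's representation theorem we may assume almost sure convergence to an invariant limit $(T,\tau)$. We will show that $\tau(v)$ is the time at which the cluster of $v$ becomes infinite.

By Lemma 3, $\mu_e$ and $T_e$ remain independent in the limit, so $T_e\ne\mu_e$ almost surely. Define
$$O=\{e:T_e<\mu_e\}.$$
In each approximation, $T^n_e\le\mu^n_e$ forces the endpoints of $e$ to have equal removal times. Hence $\tau$ is constant on the clusters of $O$.

*Frozen clusters are infinite.* Suppose $K$ is a finite cluster of $O$ on which $\tau<m$, for an integer $m$. Each edge leaving $K$ has $T_e>\mu_e$. Because of the discrete coordinates, for all large $n$ every edge leaving $K$ has $T^n_e>m$ or $T^n_e>\mu^n_e$.

Let $v\in K$. For large $n$, each edge of the cluster removed together with $v$ satisfies $T^n_e\le\mu^n_e=\tau^n(v)<m$. So that cluster lies in $K$. But for fixed $K$, model $n$ removes a cluster contained in $K$ by time $m$ with probability at most $|K|m\zeta_n\to0$. By Fatou's lemma and a countable union over $K$ and $m$, almost surely every $v$ with $\tau(v)<\infty$ lies in an infinite cluster of $O$. All edges of this cluster have $T_e<\tau(v)$.

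*Unfrozen clusters are finite.* Fix $t$. Suppose that $\tau(o)>t$ and that the cluster of $o$ at time $t$ has at least $M$ vertices. Almost surely this is witnessed by a finite tree on which $T<t$ and $\tau>t$. For large $n$ the tree lies in a live cluster at step $\lceil t/h_n\rceil$. Fatou's lemma and Propositions 4 and 8 give the bounds in (c).

Letting $M\to\infty$, unfrozen clusters are almost surely finite at all rational times. They are then finite at all times, since clusters only grow.

*Conclusion.* If $T_e<\mu_e$, both endpoints of $e$ have finite clusters at time $T_e$. If $T_e>\mu_e$, one endpoint lies in an infinite cluster of earlier edges. This is (1), and $\tau$ has the stated meaning.

For (a), note that $\tau(o)=0$ is impossible. On $\{\tau(o)=t\}$ with $0<t<\infty$, the size of the unfrozen cluster at time $t'$ tends to infinity as $t'\uparrow t$. The uniform bound (c) therefore gives $\mathbb P(\tau(o)=t)=0$. Nothing can freeze before $t_c$. If $t>t_c$ and $\mathbb P(\tau(o)\le t)=0$, then every edge with $T_e\le t$ is open at time $t$. This produces an infinite unfrozen cluster, a contradiction.

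For (b), let $S$ be a finite edge set, $f$ a local function of a vertex set, and $g$ a bounded continuous function. With $W=W^n_{\lceil t/h_n\rceil}$, Lemma 3 gives
$$\mathbb E\big[f(W)\mathbf 1\{S\text{ is inside }W\}\,g(T^n_S)\big]=\mathbb E\big[f(W)\mathbf 1\{S\text{ is inside }W\}\big]\,\mathbb E g(T^n_S).$$
Since $t$ is not an atom of $\tau(o)$, this identity passes to the limit with $W=\{\tau>t\}$. ∎

## 6. Proof of Theorem B

### 6.1 The discrete model

Fix $h,\zeta\in(0,1]$ and start from the empty configuration. Seeds fall at rate $1$ and lightning strikes at rate $\zeta$. At step $k$, every site seeded during $((k-1)h,kh]$ first becomes occupied. Then the union $B_k$ of the occupied clusters meeting the struck set $A_k$ burns. After each step all clusters are almost surely finite.

Call the sites of $A_k\cup B_k\cup\partial B_k$ *cleared* at step $k$. They are all vacant after that step. Let $a_k(v)=(k-\ell)h$, where $\ell\le k$ is the last step at which $v$ was cleared, or $\ell=0$ if there is none.

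The analogue of Lemma 3 is the following. *Given the lightning and $B_1,\dots,B_k$, the sites after step $k$ are independent, and $v$ is occupied with probability $p_k(v)=1-e^{-a_k(v)}$.* This follows by induction. Growth preserves conditional independence and changes the probability to $1-e^{-a_{k-1}(v)-h}$. By the Markov property, conditioning on $B_k$ leaves the law of the uncleared sites unchanged.

**Lemma 9.** *Let $\theta_k(M)$ be the probability that the cluster of $o$ after step $k$ has size at least $M$. For $r\ge1$ and $0<\delta\le1$,*
$$\theta_k(M)^2\le\rho^{2r}+(2r+1)\,\mathbb P(a_k(o)<\delta)+Cr(2/\delta)^{2r}M^{-1/2},$$
*where $C$ depends only on $\Delta$.*

*Proof.* Apply Lemma 1, and fix the walk $x_0,\dots,x_{2r}$. Outside an event of probability at most $(2r+1)\mathbb P(a_k(o)<\delta)$, we have $p_k(x_i)\ge\delta/2$ for every $i$.

If the ends of the walk lie in distinct clusters of size at least $M$, occupy $x_1,x_2,\dots$ in order. Just before the ends become connected, $\mathcal S_{x_i}$ holds at the next site $x_i$. By finite energy given $p_k$, the remaining probability is at most $(2/\delta)^{2r}\sum_{i=1}^{2r-1}\mathbb E[p_k(x_i)\mathbf 1_{\mathcal S_{x_i}}]$. Now use Lemma 2(ii). ∎

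**Lemma 10.** *Let $I$ be a time interval of length $1$, and let $0<\varepsilon\le1$. The probability that a site $u$ receives a seed during $I$ and is cleared within time $\varepsilon$ of that seed is at most $C(\varepsilon+h)$.*

*Proof.* A site must receive a seed between any two of its burnings. A clearing of $u$ requires a strike at $u$ or a burning within distance $1$ of $u$. So the expected number of clearings of $u$ in an interval of bounded length is bounded.

The site $u$ is cleared exactly when it is struck, or one of its neighbours is joined to a struck site by an occupied path avoiding $u$. If $u$ is not cleared, the burnt set does not depend on its state. Consequently the seeds at $u$ in step $j$ affect neither the clearings of $u$ before step $j$ nor its first clearing from step $j$ onwards.

Let $m=\lceil\varepsilon/h\rceil+1$, and let $\mathcal E_j$ be the event that $u$ is cleared within $m$ steps of step $j$. By the previous paragraph, $\mathcal E_j$ is independent of the seeds at $u$ in step $j$. Summing over the steps that meet $I$, the probability in question is at most $\sum_jh\,\mathbb P(\mathcal E_j)\le Ch(2m+1)$. ∎

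### 6.2 The limit

Let $h_n,\zeta_n\to0$. For part (a), use the models just defined. For part (b), move the time origin of model $n$ to an independent uniform point of $[n,2n]$. Lemmas 9 and 10 remain valid after averaging over this shift, using Jensen's inequality for Lemma 9.

List the seed times at $v$ increasingly as $s_i(v)$, with $s_1(v)$ the first after time $0$. In case (b) the labels run over $\mathbb Z$, and each fixed label exists with probability tending to one. Let $b_i(v)$ be the first burning time of $v$ at or after $s_i(v)$, possibly $+\infty$.

Pass to any subsequence along which $(s_i(v),b_i(v))_{i,v}$ converges in law. As before, assume that the convergence is almost sure. The limit is invariant. In case (b) it is also stationary, since a fixed time shift changes the law of model $n$ by $O(1/n)$ in total variation.

By Lemma 10, almost surely in the limit,
$$s_i(u)\ne b_j(v)\quad\text{whenever }d(u,v)\le1.\tag{6}$$
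In each discrete model, adjacent occupied sites burn together. So, for $d(u,v)\le1$,
$$[s_i(u),b_i(u)]\cap[s_j(v),b_j(v)]\ne\emptyset\ \Longrightarrow\ b_i(u)=b_j(v).\tag{7}$$
By (6), any such intersection in the limit has nonempty interior. Hence (7) holds in the limit too. Define
$$\eta_t(v)=\mathbf 1\{s_i(v)\le t<b_i(v)\text{ for some }i\}.$$

By (6) and (7) with $u=v$, this process is càdlàg, satisfies (F1), and jumps down exactly at the finite times $b_i(v)$. By (7), all sites of a cluster of $\eta_t$, or of $\eta_{t-}$, have the same next burning time.

For $t\ge0$, the seeds after time $t$ are independent of $(s_i(v)\wedge t,\,b_i(v)\wedge t)_{i,v}$ in every discrete model, and hence in the limit. In case (b), stationarity extends this independence of future seeds from the past to negative times.

*Only infinite clusters burn.* Suppose $v$ burns at time $t=b_i(v)$ and its cluster $K$ in $\eta_{t-}$ is finite. All of $K$ burns at time $t$. Let $u\in\partial K$. By (6), $u$ has no seed at time $t$. Since $\eta_{t-}(u)=0$, its last seed before $t$, if there is one, burns strictly before $t$.

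So for all large $n$, every site of $\partial K$ is vacant when $v$ burns at time $b^n_i(v)$ in model $n$. The burning cluster then lies in $K$. For a fixed finite $K$ and a fixed bounded time interval, such a fire has probability $O(\zeta_n)$. Fatou's lemma and a countable union show that the event we started from has probability zero.

*There is no infinite cluster at a fixed time.* Fix $t$ and $\delta\in(0,1]$, with $t>2\delta$ in case (a). Choose $t'\in(t-\delta,t)$ that is not an atom of any $b_i(v)$. The discrete configurations at time $t'$ then converge to $\eta_{t'}$.

If $a_k(o)<\delta$ at the corresponding step, then $o$ was cleared during $[t'-\delta-h_n,t']$. The upper limit of this probability is at most $(\Delta+1)\mathbb P(o\text{ burns in }[t'-\delta,t'])$. Apply Lemma 9, let $n\to\infty$, and then let $t'\uparrow t$. For the cluster $K_{t-}$ of $o$ in $\eta_{t-}$ we obtain
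$$\mathbb P(|K_{t-}|\ge M)^2\le\rho^{2r}+Cr\,\mathbb P\big(o\text{ burns in }[t-2\delta,t)\big)+Cr(2/\delta)^{2r}M^{-1/2}.\tag{8}$$

Burning times are locally finite, and the interval in (8) excludes $t$. So the probability on the right tends to zero with $\delta$. Let $M\to\infty$, then $\delta\to0$, then $r\to\infty$. It follows that $\eta_{t-}$ almost surely has no infinite cluster. In particular, almost surely nothing burns at the fixed time $t$, and $\eta_t=\eta_{t-}$.

*All infinite clusters burn.* Suppose that an infinite cluster of some $\eta_{t-}$ does not burn at time $t$. Its sites share their next burning time, so it stays occupied past a later rational time. We have just shown that this has probability zero. This proves (F2).

For the rest of (a), let $t_*$ satisfy $1-e^{-t_*}=p_c^{\rm site}$. Before $t_*$ the seeded sites contain no infinite cluster, and nothing burns at the fixed time $t_*$. If almost surely nothing burned by some $t>t_*$, then $\eta_t$ would be supercritical Bernoulli percolation. This contradicts the absence of infinite clusters at time $t$.

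### 6.3 Criticality of the stationary state

Let $q=\mathbb P(\eta_0(o)=0)$. Then $q>0$, since $\eta_0$ has no infinite cluster. The root becomes occupied at mean rate $q$, so by stationarity it also burns at mean rate $q$.

The probability on the right of (8) is therefore at most $2\delta$. Taking $\delta=e^{-r}$ and $r=\lfloor c\sqrt{\log M}\rfloor$, with $c$ small, gives the upper bound in (b).

For the lower bound, note that between two burnings of $o$, the size of its cluster must pass from below $M$ to at least $M$. Such passages thus occur at mean rate at least $q$. The event $\{|K(o)|\ge M\}$ is increasing and depends on finitely many sites, so each passage is caused by a seed. Hence
$$q\le\sum_v\mathbb P\big(|K(o)|<M,\text{ and }|K(o)|\ge M\text{ once $v$ is occupied}\big).$$

By mass transport, the right side is the expected number of sites whose cluster passes from size below $M$ to at least $M$ when $o$ is occupied. There are at most $\Delta M$ such sites. There are none unless a neighbour of $o$ has a cluster of size at least $(M-1)/\Delta$. Taking $M=\Delta m+1$ gives
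$$\mathbb P(|K(o)|\ge m)\ge\frac q{\Delta^2(\Delta m+1)}.$$

Finally, for every $t>0$ the root burns during $(0,t]$ with positive probability. The infinite cluster that burns is contained in the union of $\eta_0$ and the sites seeded during $(0,t]$. These sites form a Bernoulli set of density $1-e^{-t}$, independent of $\eta_0$. This proves the last assertion of (b). ∎
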